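\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{innermain}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnermain{#1}\innermain}{\endinnermain}
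\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title{Microlocal Weyl laws for singular sub-Riemannian Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\newpage

\section{Introduction}
We prove the microlocal Weyl law, to every order, on all closed real analytic sub-Riemannian manifolds, and we study how far analyticity can be relaxed. The main statements are collected here. The facts about integrals on which they rest are proved in Appendices \ref{app_exp} and \ref{app_def}.

\paragraph{Setting.}
Let $M$ be a closed connected smooth manifold of dimension $n\geq2$, with a smooth positive measure $\mu$. Smooth vector fields $X_1,\dots,X_m$ generate a \emph{sub-Riemannian} (sR) structure $(M,D,g)$. We write $D^j$ for the sheaf of $C^\infty$-modules spanned by their brackets of length at most $j$, so that $D=D^1$, and we assume that $D^s=TM$ for some $s$. The ranks in the \emph{flag} $D^1\subset\dots\subset D^s$ may vary. The points near which they do are called \emph{singular}, and the structure is \emph{equiregular} if there is none. The sR Laplacian
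$$
\triangle=-\sum_{i=1}^mX_i^*X_i=\sum_{i=1}^m\big(X_i^2+\mathrm{div}_\mu(X_i)X_i\big)
$$
has an orthonormal eigenbasis $(\phi_j)$ in $L^2(M,\mu)$, with $-\triangle\phi_j=\lambda_j\phi_j$. For a bounded operator $A$ we set
$$
N_A(\lambda)=\sum_{\lambda_j\leq\lambda}\langle A\phi_j,\phi_j\rangle,\qquad N(\lambda)=\#\{j\mid\lambda_j\leq\lambda\}.
$$
Pseudo-differential operators are classical and of integer order, $\mathcal M_f$ is the multiplication by $f$, and $\Omega$ is the Liouville measure of $T^*M$. We write $u\asymp v$ when $u/v$ stays between two positive constants. A function $u$ is \emph{regularly varying} of index $\gamma$ if $u(c\lambda)/u(\lambda)\to c^\gamma$ as $\lambda\to+\infty$ for all $c>0$, and \emph{slowly varying} if this holds with $\gamma=0$.

\paragraph{Weyl measures.}
Following Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT}, we say that the \emph{microlocal Weyl measure} exists if there is a probability measure $W_\triangle$ on $S^*M$ such that
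$$
\lim_{t\to0^+}\frac{\Tr(Ae^{t\triangle})}{\Tr(e^{t\triangle})}=\int_{S^*M}a\,dW_\triangle
$$
for every pseudo-differential operator $A$ of order $0$ with principal symbol $a$. Testing only on the operators $\mathcal M_f$ defines the \emph{local Weyl measure} $w_\triangle$ on $M$.

\paragraph{Known Weyl laws in sR geometry.}
M\'etivier \cite{Me} found the asymptotics of $N$ in the equiregular case, and the results of Menikoff and Sj\"ostrand \cite{MS} cover some singular cases. In general, $N(r^{-2})\asymp\int_M\mu(\mathrm B_{\rm sR}(q,r))^{-1}d\mu(q)$ by the estimate of Fefferman and Phong \cite{FP}. Chen, Chen and Li \cite{CCL} determined the order of this integral for homogeneous vector fields.

The closest work to ours is \cite{CHT}. It gives an expansion of $\Tr(\mathcal M_fe^{t\triangle})$, the existence of $w_\triangle$, and a law $N(\lambda)\sim\mathrm{Cst}\,\lambda^\gamma\ln^k\lambda$ in three situations: equiregular, stratified nilpotentizable, and real analytic \cite[Theorems I, II.1, II.2]{CHT}. The microlocal law is obtained in \cite{CHT1,Ta} for contact structures and in \cite{CHT} for equiregular ones. Four matters are left open in \cite{CHT}:
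\begin{itemize}
\item the microlocal law in the singular case (Introduction);
\item Weyl laws for classes of non-analytic functions, in particular o-minimal ones (Section 9.4);
\item whether the heat trace can fail to be regularly varying (Section 2.3);
\item which pairs $(\gamma,k)$ occur (Section 9.1).
\end{itemize}
We address each of them below.

\paragraph{Smooth sR structures.}
Part \ref{part_smooth} makes no assumption on the singularities. Let $\g=\g_1\oplus\dots\oplus\g_s$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$. We give it its dilations $\delta_r$ and a scalar product for which the layers are orthogonal, and we identify it with its group through the exponential map. Let $p$ be the heat kernel at time $1$ of the left-invariant sub-Laplacian of this group, and let $\widehat p(\eta)=\int_\g e^{i\eta\cdot y}p(y)\,dy$ be its \emph{Euclidean} Fourier transform. Replacing $e_i$ by $X_i$ in brackets of length at most $s$ defines a linear map $y\mapsto X_y$ from $\g$ to vector fields. We define $\eta_r:T^*M\to\g$, a bundle of ellipsoids $\B_r$, and its volume $\V(r)$, by
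$$
\eta_r(q,\xi)\cdot y=\langle\xi,X_{\delta_ry}(q)\rangle,\qquad\B_r=\{|\eta_r|\leq1\},\qquad\V(r)=\Omega(\B_r).
$$
By \cite{NSW}, $\V(r)$ is comparable to the Fefferman--Phong integral.

\begin{mainthm}{I}\label{thm_smooth}
For every pseudo-differential operator $A$ of order $0$, with principal symbol $a$, we have as $r\to0^+$
\begin{equation}\label{leading}
\Tr(Ae^{r^2\triangle})=\frac1{(2\pi)^n}\int_{T^*M}a\;\widehat p(\eta_r)\,d\Omega+\mathrm O(r\V(r)).
\end{equation}
There is a constant $C$, independent of $A$, such that if $a\geq0$ then
\begin{equation}\label{twosided}
\frac1C\int_{\B_r}a\,d\Omega-\mathrm o(\V(r))\leq\mathrm{Re}\,\Tr(Ae^{r^2\triangle})\leq C\int_{\B_r}a\,d\Omega+\mathrm o(\V(r)).
\end{equation}
\end{mainthm}

Inequality \eqref{twosided} is a microlocal Fefferman--Phong estimate. It identifies the support of the Weyl measures, and shows that their measure class depends only on $D$ (Corollary \ref{cor_support}).

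\paragraph{Quasianalytic sR structures.}
The hypotheses of Part \ref{part_tame} bear on the flag alone; the metric and the measure are only smooth. A \emph{graded generating family} on an open set is a finite family of vector fields $Z_l$, with degrees $d_l\in\{1,\dots,s\}$, such that each $D^j$ is spanned by the $Z_l$ with $d_l\leq j$. Given a class $\cC$ of smooth functions, we say that \emph{the flag is of class $\cC$} if every point has a neighborhood with a smooth chart, a smooth frame of $TM$, and a graded generating family whose components in that frame are functions of class $\cC$ of the coordinates.

A \emph{quasianalytic class} is a family of algebras of smooth functions which contains the polynomials, contains no nonzero flat germ, and is closed under composition, differentiation, division by a coordinate and local inversion \cite[Section 3]{BM}. Real analytic functions form such a class. So do the smooth functions that are locally definable in a polynomially bounded o-minimal structure \cite{Mi}. In the three situations of \cite{CHT} the flag is of analytic class: near a regular point an adapted frame gives constant components, and near a nilpotentizable point the components can be taken polynomial.

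\begin{mainthm}{II.1}\label{thm_qa}
Assume that the flag is of a quasianalytic class. There exists $\ell\in\N^*$ such that, for every pseudo-differential operator $A$, there is a complete asymptotic expansion
\begin{equation}\label{expansion}
\Tr(Ae^{t\triangle})\sim\sum_{j\geq j_0(A)}\ \sum_{i=0}^{2n}c_{ij}(A)\,t^{j/\ell}|\ln t|^i\qquad\text{as }t\to0^+,
\end{equation}
in which only $i\leq n$ occurs if $A=\mathcal M_f$. The microlocal Weyl measure exists. There are $c>0$, $\gamma\in\Q$ and $k\in\{0,\dots,n\}$, with $(\gamma,k)$ depending only on $D$, such that for $A$ of order $0$
\begin{align*}
\Tr(Ae^{t\triangle})&=c\,\Big(\int_{S^*M}a\,dW_\triangle+\mathrm o(1)\Big)\frac{|\ln t|^k}{t^\gamma},\\
N_A(\lambda)&=\frac c{\Gamma(\gamma+1)}\Big(\int_{S^*M}a\,dW_\triangle+\mathrm o(1)\Big)\lambda^\gamma\ln^k\lambda.
\end{align*}
\end{mainthm}

For $A=\mathcal M_f$, in the three situations above, this recovers the expansions of \cite{CHT}. We also show that $k=n$ forces $2\gamma$ to be an integer, while every rational $\gamma\geq n/2$ occurs if $k\leq n-8$ (Proposition \ref{prop_range}).

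Among Denjoy--Carleman classes the hypothesis is optimal. Such a class is defined by local bounds $|\partial^\alpha f|\leq C^{|\alpha|+1}\alpha!\,\mathsf m_{|\alpha|}$, for a logarithmically convex sequence $(\mathsf m_j)$. It is called quasianalytic if $\sum_j\mathsf m_j/((j+1)\mathsf m_{j+1})=\infty$.

\begin{mainthm}{II.2}\label{thm_DC}
Fix $n\geq2$ and a Denjoy--Carleman class $\cC$. Consider the sR structures generated by vector fields of class $\cC$ on closed analytic $n$-manifolds. The following are equivalent:
\begin{itemize}
\item[(i)] $\cC$ is quasianalytic;
\item[(ii)] $W_\triangle$ exists for all these structures;
\item[(iii)] $w_\triangle$ exists for all these structures;
\item[(iv)] $N$ is regularly varying for all these structures.
\end{itemize}
\end{mainthm}

For $n=2$ our counterexample has exactly two singular points. Hence stratifiability of the singular set guarantees none of these properties.

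\paragraph{O-minimal sR structures.}
Flat functions can be allowed if they do not oscillate. Let $\mathfrak S$ be an o-minimal expansion of the real field. By \cite{Sp} we may enlarge it so that it contains $\exp$. We call the flag \emph{definable} if it is of the class of smooth functions locally definable in $\mathfrak S$. We write $\ln^{[j]}$ for the $j$-th iterate of $\ln$.

\begin{mainthm}{II.3}\label{thm_omin}
Assume that the flag is definable in $\mathfrak S$.
\begin{itemize}
\item[(a)] For every $\mathfrak S$, the function $N$ is regularly varying, with an index $\gamma$ that depends only on $D$, and for $A$ of order $0$
$$
N_A(\lambda)=\frac1{(2\pi)^n\Gamma(\gamma+1)}\int_{T^*M}a\;\widehat p(\eta_{1/\sqrt\lambda})\,d\Omega+\mathrm o(N(\lambda)).
$$
Moreover, for every $j\in\N$ we have $N(\lambda)\sim v_j(\lambda)\,\chi_j(\ln^{[j]}\lambda)$, with $v_j$ definable and $\chi_j$ slowly varying.
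\item[(b)] Suppose that $\mathfrak S$ is the Pfaffian closure of a polynomially bounded o-minimal structure with analytic cell decomposition. Then $W_\triangle$ exists, and $N$ is asymptotically equivalent to a definable function.
\end{itemize}
\end{mainthm}

Part (b) covers all flags definable in $\R_{\rm an,exp}$, hence the log-analytic class suggested in \cite{CHT}. There $\gamma$ can be irrational (Example \ref{ex_irr}). Part (a) needs no growth restriction on $\mathfrak S$, and applies also to transexponential structures \cite{Tr}. We do not know whether $W_\triangle$ exists for every $\mathfrak S$; see Remark \ref{rem_open}.

\paragraph{The phase space formula.}
We do not stratify the singular set. We write the semigroup, to any order, as an average of flows of the vector fields $X_y$, and we linearize the resulting phase by Kuranishi's change of variable. The trace becomes
$$
\int H\big(q,r,\eta_r(q,\xi),\xi\big)\,dq\,d\xi,\qquad r=\sqrt t,
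$$
where $H$ is smooth down to $r=0$, rapidly decreasing in its third argument, and a classical symbol in the fourth. All the singularities are then carried by the explicit map $\eta_r$, to which we apply resolution of singularities or o-minimality.

The parametrix rests on the lifting idea of Rothschild and Stein \cite{RS}, in a form close to that of Goodman \cite{Go}. Related heat kernel expansions are in \cite{BA,CHT2}. Averages of flows, and the limit subalgebras of Section \ref{sec_proofI}, are basic objects in the work of Androulidakis, Mohsen and Yuncken \cite{AMY,Mo}.

\part{Smooth case}\label{part_smooth}

\section{A phase space formula for the trace}

\subsection{Preliminaries and statement}
We shall use three properties of $\eta_r$. First, since $D^s=TM$, for $0<r\leq1$ we have
\begin{equation}\label{size}
C^{-1}r^s|\xi|\leq|\eta_r(q,\xi)|\leq Cr|\xi|,\qquad C^{-1}r^{-n}\leq\V(r)\leq Cr^{-ns}.
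\end{equation}
Second, $\eta_r$ is linear in $\xi$. So if $a$ is homogeneous of degree $0$, then
\begin{equation}\label{radial}
\int_{T^*M}a\,\psi(|\eta_r|)\,d\Omega=n\int_0^\infty\psi(u)u^{n-1}du\int_{\B_r}a\,d\Omega.
\end{equation}
Third, let $(Z_l,d_l)$ be a graded generating family and put $\zeta_r=(r^{d_l}\langle\xi,Z_l(q)\rangle)_l$. Expressing the $X_y$ through the $Z_l$, and conversely, gives matrices $E,E'$, smooth in $q$ and polynomial in $r$, such that
\begin{equation}\label{generators}
\eta_r=E(q,r)\zeta_r,\qquad\zeta_r=E'(q,r)\eta_r.
\end{equation}
In particular $|\eta_r|\asymp|\zeta_r|$ over compact sets.

We identify $\R^n$ with the hemisphere $\{(\rho,\omega)\in\mathbb S^n\mid\rho>0\}$ by $\xi=\omega/\rho$, and we denote its closure by $\overline{\R^n}$. Then $\langle\xi\rangle=(1+|\xi|^2)^{1/2}=1/\rho$ and $d\xi=\rho^{-n-1}d\sigma$, where $d\sigma$ is the spherical measure. A classical symbol of order $d$ is the product of $\langle\xi\rangle^d$ and a function that is smooth on $\overline{\R^n}$. An \emph{amplitude of order $d$} on a chart $U$ is a function $H(q,r,\eta,\xi)$ such that $\langle\xi\rangle^{-d}H$ is a smooth function of $(q,r,\xi)\in U\times\R\times\overline{\R^n}$ with values in the Schwartz functions of $\eta$.

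Fix a finite partition of unity $(\theta_\alpha)$ subordinate to coordinate balls $U_\alpha$.

\begin{proposition}\label{prop_phase}
Let $A$ have order $d$ and let $L>0$. There are amplitudes $H_\alpha$ of order $d$, supported over $\supp\theta_\alpha$, such that
\begin{equation}\label{phase}
\Tr(Ae^{r^2\triangle})=\sum_\alpha\int_{U_\alpha\times\R^n}H_\alpha\big(q,r,\eta_r(q,\xi),\xi\big)\,dq\,d\xi+\mathrm O(r^L).
\end{equation}
If $A=\mathcal M_f$, they do not depend on their last argument. If $d=0$, then for $0\leq r\leq1$
\begin{equation}\label{H0}
\big|H_\alpha(q,r,\eta,\xi)-(2\pi)^{-n}\theta_\alpha(q)a(q,\xi)\widehat p(\eta)\big|\leq C(r+|\xi|^{-1})\langle\eta\rangle^{-n-1}.
\end{equation}
\end{proposition}

\subsection{Lifting}
Set $\Phi_q(y)=\exp(X_y)(q)$. We choose a ball $O$ centered at $0\in\g$ on which all the maps $\Phi_q$ are submersions. Let $L_i(y)=\frac{\ad y}{1-e^{-\ad y}}e_i$ be the left-invariant vector field associated with $e_i$. Homogeneity refers to the dilations $\delta_r$, with the convention that $L_i$ has degree $-1$.

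\begin{lemma}\label{lem_lift}
There are vector fields $\widetilde X_i^q$ on $O$, smooth in $q$, such that $d\Phi_q\,\widetilde X_i^q=X_i\circ\Phi_q$, and such that the Taylor series of $\widetilde X_i^q-L_i$ at $0$ has only terms of degree $\geq0$.
\end{lemma}

\begin{proof}
For bounded $y,z\in\g$, the definition of $X_y$ gives
\begin{equation}\label{bracket}
[X_{\delta_ry},X_{\delta_rz}]=X_{\delta_r[y,z]}+\mathrm O(r^{s+1})\qquad\text{in }C^\infty.
\end{equation}
By variation of constants, $d\Phi_q(y)z$ is the value at $\Phi_q(y)$ of $\int_0^1(\exp\tau X_y)_*X_z\,d\tau$. Taylor's formula in $\tau$ then shows that $d\Phi_q(\delta_ry)\delta_rz$ is the value at $\Phi_q(\delta_ry)$ of
$$
\sum_{j<s}\frac{(-\ad X_{\delta_ry})^j}{(j+1)!}X_{\delta_rz}+\mathrm O(r^{s+1}).
$$
For $z=L_i(y)$ this equals $rX_i+\mathrm O(r^{s+1})$ by \eqref{bracket}, and $\delta_rz=rL_i(\delta_ry)$. Thus the defect $X_i\circ\Phi_q-d\Phi_q\,L_i$ is $\mathrm O(r^s)$ at $\delta_ry$. We define $\widetilde X_i^q-L_i$ as the image of the defect under a smooth right inverse of $d\Phi_q$. The Taylor series of its coefficients contain only monomials of degree $\geq s$, and each coordinate derivative has degree $\geq-s$.
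\end{proof}

\subsection{The parametrix}
Let $Q=\sum_jj\dim\g_j$, $\mathcal L=\sum_iL_i^2$, and $u_{[t]}=t^{-Q/2}u\circ\delta_{1/\sqrt t}$. The function $p$ is even and nonnegative, has integral $1$, and belongs to the Schwartz space $\mathcal S(\g)$; moreover $e^{t\mathcal L}u=u*p_{[t]}$ \cite[Chapter 1.G]{FS}. Fix $\chi\in C_c^\infty(O)$ equal to $1$ near $0$.

\begin{lemma}\label{lem_param}
There are $p_j\in C^\infty(M,\mathcal S(\g))$, with $p_0=p$, such that the smoothing operators
$$
K_J(r^2)f(q)=\sum_{j<J}r^j\int_\g\chi(\delta_ry)\,p_j(q,y)\,f(\Phi_q(\delta_ry))\,dy
$$
satisfy $\Tr(Ae^{r^2\triangle})=\Tr(AK_J(r^2))+\mathrm O(r^{J-C_A})$ for all large $J$, with $C_A$ independent of $J$.
\end{lemma}

\begin{proof}
Let $P=P^q$ be the transpose, with respect to $dy$, of $\sum_i\big((\widetilde X_i^q)^2+(\mathrm{div}_\mu(X_i)\circ\Phi_q)\widetilde X_i^q\big)$. By Lemma \ref{lem_lift}, its Taylor series is $\sum_{i\geq0}P_i$, where $P_0=\mathcal L$ and $P_i$ is homogeneous of degree $i-2$, with polynomial coefficients that are smooth in $q$. For $j\geq1$ we define inductively
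$$
u_j=\sum_{i=1}^jP_ip_{j-i},\qquad p_j=\int_0^1\tau^{j/2-1}\,(u_j)_{[\tau]}*p_{[1-\tau]}\,d\tau.
$$
On each half of $(0,1)$, one factor of the convolution is bounded in $\mathcal S(\g)$ and the other has bounded absolute moments of every order. Since the group law is polynomial, the convolution is bounded in $\mathcal S(\g)$, as are its derivatives in $q$. Hence $p_j\in C^\infty(M,\mathcal S(\g))$. By scaling and Duhamel's formula, $k_j=t^{j/2}(p_j)_{[t]}$ solves
$$
(\partial_t-\mathcal L)k_j=t^{j/2-1}(u_j)_{[t]}=\sum_{i=1}^jP_ik_{j-i}.
$$
Therefore
$$
(\partial_t-P)\sum_{j<J}k_j=-\sum_{j<J}\Big(P-\sum_{i<J-j}P_i\Big)k_j.
$$
The operator in parentheses is a finite sum of smooth functions times homogeneous polynomial operators of degree $\geq J-j-2$. The terms in which $\chi$ is differentiated are $\mathrm O(t^\infty)$. So $w=(\partial_t-P)(\chi\sum_{j<J}k_j)$ has norm $\mathrm O(r^{J-2-Q-sl})$ in $C^l(M\times\g)$, where $t=r^2$.

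The operator $R(t)=\partial_tK_J(t)-K_J(t)\triangle$ is $f\mapsto\int w\,f\circ\Phi_q\,dy$. Its kernel is the integral of $w$ along the fibers of the submersion $(q,y)\mapsto(q,\Phi_q(y))$, so it obeys the same bounds. The trace norm of $AR(t)$ is thus $\mathrm O(r^{J-C_A})$. Finally $K_J(t)f\to f$ as $t\to0$ for smooth $f$. Testing on eigenfunctions gives
$$
K_J(t)-e^{t\triangle}=\int_0^tR(\tau)e^{(t-\tau)\triangle}\,d\tau,
$$
and the lemma follows because $\|e^{t\triangle}\|\leq1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_phase}}
Take $J$ large and write $\Tr(AK_J)=\sum_\alpha\Tr(K_JA\theta_\alpha)$. We may assume that $O$ is so small that $\Phi_q(O)$ stays in a compact subset of $U_\alpha$ for $q$ near $\supp\theta_\alpha$. For $q'$ near that compact set, the kernel of $A\theta_\alpha$ with respect to Lebesgue measure is
$$
(2\pi)^{-n}\int e^{i(q'-q)\cdot\xi}\,b(q,\xi)\,d\xi.
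$$
Here $b$ is a classical symbol of order $d$, supported over $\supp\theta_\alpha$, with principal part $\theta_\alpha a$. If $A=\mathcal M_f$ then $b=\theta_\alpha f$. A vector field is invariant under its own flow, so in the chart
$$
\Phi_q(y)-q=S(q,y)X_y(q),\qquad S(q,y)=\int_0^1d(\exp\tau X_y)_q\,d\tau.
$$
Since $S(q,0)$ is the identity, $S$ is invertible if $O$ is small. Put
$$
\widetilde b(q,y,\xi)=\chi(y)\,|\det S(q,y)|^{-1}\,b\big(q,(S(q,y)^*)^{-1}\xi\big).
$$
This is a classical symbol of order $d$, smooth and compactly supported in $(q,y)$. We integrate the kernel of $K_JA\theta_\alpha$ over the diagonal, and take $S(q,\delta_ry)^*\xi$ as the new frequency variable. The phase becomes $\eta_r(q,\xi)\cdot y$, and we obtain the term of index $\alpha$ in \eqref{phase}, with
$$
H_\alpha(q,r,\eta,\xi)=(2\pi)^{-n}\sum_{j<J}r^j\int_\g e^{i\eta\cdot y}\,p_j(q,y)\,\widetilde b(q,\delta_ry,\xi)\,dy.
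$$
All derivatives of $\langle\xi\rangle^{-d}\widetilde b(q,\delta_ry,\xi)$ grow at most polynomially in $y$, so $H_\alpha$ is an amplitude of order $d$.

The computation is justified by Fubini's theorem when $b$ has compact support in $\xi$. The general case follows by cutting $b$ off at frequency $1/\varepsilon$ and letting $\varepsilon\to0$ with $r$ fixed. Indeed $K_J$ is smoothing, and \eqref{size} gives dominated convergence in \eqref{phase}. Finally $H_\alpha(q,0,\eta,\xi)=(2\pi)^{-n}\widehat p(\eta)b(q,\xi)$, which yields \eqref{H0}. \qed

\section{Microlocal Weyl law in the smooth case}

\subsection{Support of the Weyl measures}
Taking $A$ to be the identity in \eqref{twosided} gives
\begin{equation}\label{FPV}
\Tr(e^{r^2\triangle})\asymp\V(r).
\end{equation}

\begin{corollary}\label{cor_support}
If $W_\triangle$ exists, a point of $S^*M$ lies in its support if and only if each of its conic neighborhoods $\Gamma$ satisfies $\liminf_{r\to0}\Omega(\B_r\cap\Gamma)/\V(r)>0$. If two sR structures have the same sheaf $D$ and have microlocal Weyl measures $W$ and $W'$, then $C^{-1}W\leq W'\leq CW$ for some $C$. The analogous statements hold for local Weyl measures.
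\end{corollary}

\begin{proof}
Divide \eqref{twosided} by \eqref{FPV}. For the second assertion, note that by \eqref{radial} and \eqref{generators}, the integrals $\int_{\B_r}a\,d\Omega$ for the two structures are comparable, uniformly in $r$ and in $a\geq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_smooth}}\label{sec_proofI}
By \eqref{size}, $|\xi|^{-1}\leq Cr|\eta_r|^{-1}$. So Proposition \ref{prop_phase} bounds the error in \eqref{leading} by
$$
Cr\int(1+|\eta_r|^{-1})\langle\eta_r\rangle^{-n-1}d\Omega+\mathrm O(1).
$$
This is $\mathrm O(r\V(r))$ by \eqref{radial}, because $n\geq2$. The upper bound in \eqref{twosided} follows from \eqref{leading}, \eqref{radial} and $|\widehat p(\eta)|\leq C\langle\eta\rangle^{-n-1}$. For the lower bound we have no information on the sign of $\widehat p$. We show instead that the relevant marginals of $\widehat p$ are nonnegative in the limit.

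\paragraph{Reduction to limit triples.}
Fix a Riemannian metric on $M$. Given $(q,r)$, let $B:\g\to T_qM$ be the map $y\mapsto X_{\delta_ry}(q)$. Let $\h$ be its kernel and let $B^+:T_qM\to\h^\perp$ be the inverse of $B|_{\h^\perp}$. Set
$$
\sigma=\|B^+\|^{-1}\geq C^{-1}r^s,\qquad T=\sigma B^+.
$$
The triple $(q,\h,T)$ lies in the compact space of all triples in which $\h$ has codimension $n$ and $T:T_qM\to\h^\perp$ has norm $1$. For $\psi=\widehat p$, or for $\psi=\psi_0$ the indicator function of the unit ball, define on that space
$$
F_\psi(q,\h,T)=\int_{\h^\perp}a(q,T^*\eta)\,\psi(\eta)\,d\eta.
$$
This function is continuous, because $T^*\eta\neq0$ for almost every $\eta\in\h^\perp$. The substitution $\eta=B^*\xi$ shows that $\int a\,\psi(\eta_r)\,d\Omega$ is the integral of $F_\psi$ against a positive measure on $M$. This measure is independent of $\psi$ and its mass is a constant times $\V(r)$. By compactness, it suffices to prove that $F_{\widehat p}\geq cF_{\psi_0}$ at each limit $(q,\h,T)$ of triples $(q_\nu,\h_\nu,T_\nu)$ with $r_\nu\to0$, for a constant $c>0$ independent of the limit and of $a$.

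\paragraph{A subalgebra.}
For such a limit put $\mathfrak e=\mathrm{Im}\,T$ and $\kk=\h\oplus\mathfrak e$. We claim that
\begin{equation}\label{kk}
[\kk,\kk]\subset\h.
\end{equation}
Every $y\in\kk$ is a limit of vectors $y_\nu=h_\nu+T_\nu v_\nu$, with $h_\nu\in\h_\nu$ and $v_\nu$ bounded. Then $B_\nu y_\nu=\mathrm O(\sigma_\nu)$. So the vector field $X_{\delta_{r_\nu}y_\nu}$ is $\mathrm O(r_\nu)$ in $C^1$, and its value at $q_\nu$ is $\mathrm O(\sigma_\nu)$. For two such sequences, \eqref{bracket} gives
$$
B_\nu[y_\nu,y'_\nu]=\mathrm O(r_\nu\sigma_\nu+r_\nu^{s+1})=\mathrm O(r_\nu\sigma_\nu).
$$
Applying $B_\nu^+$, we see that $[y_\nu,y'_\nu]$ is at distance $\mathrm O(r_\nu)$ from $\h_\nu$. This proves \eqref{kk}.

\paragraph{Positivity.}
We have $\h^\perp=\mathfrak e\oplus\kk^\perp$, and $T^*$ vanishes on $\kk^\perp$. By Fourier inversion along $\kk^\perp$,
$$
F_{\widehat p}=(2\pi)^{\dim\kk^\perp}\int_{\mathfrak e}a(q,T^*\beta)\,\kappa(\beta)\,d\beta,\qquad\kappa(\beta)=\int_\kk e^{i\beta\cdot y}p(y)\,dy.
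$$
By \eqref{kk}, $\kk$ is a subgroup, and $y\mapsto e^{i\beta\cdot y}$ is a character of it for each $\beta\in\mathfrak e$. With $u=p_{[1/2]}$, the semigroup property and evenness give $p(y)=\int_\g u(x)u(xy)\,dx$. Nilpotent groups are unimodular, so $\g/\kk$ has an invariant measure $d\dot x$, and
$$
\kappa(\beta)=\int_{\g/\kk}\Big|\int_\kk u(xy)e^{i\beta\cdot y}\,dy\Big|^2d\dot x\geq0.
$$
Moreover $p$ is a nonnegative Schwartz function with $p(0)=\|u\|_2^2>0$. Hence $\kappa(\beta)\geq c_0$ for $|\beta|\leq c_0$, with $c_0>0$ independent of $\kk$. Since $a$ is nonnegative and homogeneous of degree $0$,
$$
F_{\widehat p}\geq c_1\int_{\beta\in\mathfrak e,\ |\beta|\leq1}a(q,T^*\beta)\,d\beta\geq c\,F_{\psi_0}.
$$
This completes the proof. \qed

\part{Quasianalytic and o-minimal cases}\label{part_tame}

\section{Preliminaries}\label{sec_prelim}
Assume that the flag is of class $\cC$. We take each $U_\alpha$ relatively compact in a chart given by this assumption, and we now use the fiber coordinates $\xi$ dual to the given frame. This smooth linear change preserves amplitudes, and it makes $\zeta_r(q,\xi)$ a map of class $\cC$ in $(q,r,\xi)$. With the matrices of \eqref{generators}, we replace each amplitude $H$ by
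$$
H(q,r,E\zeta,\xi)\,\exp(-|\zeta-E'E\zeta|^2).
$$
This is an amplitude in the variable $\zeta$, since $|\zeta|\leq|\zeta-E'E\zeta|+C|E\zeta|$. Its value at $\zeta=\zeta_r$ is $H(q,r,\eta_r,\xi)$. So \eqref{phase} becomes
\begin{equation}\label{phasez}
\Tr(Ae^{r^2\triangle})=\sum_\alpha\int_{U_\alpha\times\R^n}H_\alpha\big(q,r,\zeta_r(q,\xi),\xi\big)\,dq\,d\xi+\mathrm O(r^L).
\end{equation}

Two further remarks will be used in both cases. First, \emph{if $\Tr(Ae^{t\triangle})/\Tr(e^{t\triangle})$ converges for every $A$ of order $0$, then $W_\triangle$ exists}. Indeed, by Theorem \ref{thm_smooth} the limit depends only on $a$, and it is a positive linear form in $a$ with value $1$ at $a=1$.

Second, the operators of order $0$ are spanned by the selfadjoint ones with $A\geq1$. For these, $N_A$ is nondecreasing and $\Tr(Ae^{t\triangle})\asymp\Tr(e^{t\triangle})$. Suppose that all the corresponding functions $\lambda\mapsto\Tr(Ae^{\triangle/\lambda})$ are regularly varying. They then have a common index $\gamma$, and Karamata's theorem \cite[Theorem 1.7.1]{BGT} gives, for every $A$ of order $0$,
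\begin{equation}\label{karamata}
N_A(\lambda)=\frac{\Tr(Ae^{\triangle/\lambda})}{\Gamma(\gamma+1)}+\mathrm o(N(\lambda)).
\end{equation}

\section{Microlocal Weyl law in the quasianalytic case}

\subsection{Examples and range of the exponents}
We write $\T=\R/2\pi\Z$, and $z_i=\sin x_i$ for $x\in\T^n$.

\begin{example}
For an equiregular structure of step $s$, the support of $W_\triangle$ is the whole sphere bundle of $(D^{s-1})^\perp$ \cite[Section 5]{CHT}. For singular structures this can fail, even over the support of $w_\triangle$. Consider on $\T^4$ the fields $\partial_1$, $\partial_2$, $z_1\partial_3$, $z_1\partial_4$, $z_2\partial_4$. The step is $2$. With $u=r+|z_1|$ and $v=u+|z_2|$,
$$
|\eta_r|\asymp r\big(|\xi_1|+|\xi_2|+u|\xi_3|+v|\xi_4|\big),\qquad\V(r)\asymp r^{-4}\ln^2r.
$$
For each $\varepsilon>0$, the region where $v\geq\varepsilon$ or $u\geq\varepsilon v$ contributes only $\mathrm O(r^{-4}|\ln r|)$. By Corollary \ref{cor_support}, $W_\triangle$ is carried by the two directions $\pm dx_3$ over $\{z_1=z_2=0\}$, although $D^\perp$ is a plane there.
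\end{example}

\begin{remark}
The powers of $|\ln t|$ in the lower order terms cannot be bounded by $k$, as they are in the statement of \cite[Theorem II.2]{CHT}. For $\partial_1$ and $z_1(1-\cos x_1)\partial_2$ on $\T^2$ we have $(\gamma,k)=(2,0)$, while the Baouendi--Grushin circle $\{x_1=\pi\}$ produces a term in $|\ln t|/t$. For pseudo-differential $A$, logarithms occur already in the Riemannian case \cite{GS}. We do not claim that the bound $2n$ in \eqref{expansion} is attained.
\end{remark}

By \eqref{size} we always have $\gamma\geq n/2$. The next statement gives a negative answer to the realization question of \cite[Section 9.1]{CHT} for $k=n$, and a positive one for $k\leq n-8$. We do not determine the full range for the remaining values of $k$.

\begin{proposition}\label{prop_range}
In Theorem \ref{thm_qa}, if $k=n$ then $2\gamma\in\N$. If $0\leq k\leq n-8$, then for every rational $\gamma\geq n/2$ the pair $(\gamma,k)$ is attained by an analytic sR structure on $\T^n$.
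\end{proposition}

\subsection{Proof of Theorem \ref{thm_qa}}\label{sec_proofqa}
Consider one term $I(r)$ of \eqref{phasez}, and put $K=n+1+|d|$. A Schwartz function of $\zeta$, multiplied by $\langle\zeta\rangle^K$, is smooth on the closed hemisphere that compactifies the $\zeta$-space. Write $\xi=\omega/\rho$ and
$$
F(q,\rho,\omega,r)=(\rho,\zeta_r(q,\omega)).
$$
The map $F$ is of class $\cC$ on $U_\alpha\times\mathbb S^n\times\R$, and does not vanish for $r\neq0$. For $\rho>0$, the point of the hemisphere corresponding to $\zeta_r(q,\xi)$ is $F/|F|$, and $\langle\zeta_r(q,\xi)\rangle=|F|/\rho$. Hence
$$
I(r)=\int_{\rho>0}G\Big(q,\rho,\omega,r,\frac F{|F|}\Big)\,\rho^{K-d-n-1}\,|F|^{-K}\,dq\,d\sigma,
$$
where $G=\langle\xi\rangle^{-d}\langle\zeta\rangle^KH_\alpha$ is extended smoothly from the hemispheres to the spheres. The exponent of $\rho$ is a nonnegative integer, so Lemma \ref{lem_exp} applies with $e=2n$. The integer $\ell$ that it provides depends neither on $A$ nor on $L$. Since $L$ is arbitrary, \eqref{expansion} follows.

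If $A=\mathcal M_f$, we first integrate in $\xi$. Let $F(q,r)$ now denote the tuple of $n\times n$ minors of the linear map $\zeta_r(q,\cdot)$. By the Cauchy--Binet formula,
\begin{equation}\label{minors}
\int_{\R^n}H_\alpha(q,r,\zeta_r(q,\xi))\,d\xi=|F|^{-1}\int_\Pi H_\alpha(q,r,\zeta)\,d\zeta,
\end{equation}
where $\Pi$ is the $n$-plane with Pl\"ucker coordinates $F/|F|$. The last integral is smooth in $(q,r,\Pi)$. It extends smoothly from the oriented Grassmannian to the sphere that contains it. Lemma \ref{lem_exp} now applies with $e=n$, $\rho=1$ and $K=1$.

Since $\Tr(e^{t\triangle})\geq1$, its expansion has a leading term $c\,t^{-\gamma}|\ln t|^k$, with $c>0$, $\gamma\in\Q$ and $k\leq n$. By \eqref{FPV} and \eqref{generators}, $(\gamma,k)$ depends only on $D$. For $A$ of order $0$ we have $|\Tr(Ae^{t\triangle})|\leq\|A\|\Tr(e^{t\triangle})$, so \eqref{expansion} contains no larger term. The quotient of the two traces therefore converges, and the two remarks of Section \ref{sec_prelim} complete the proof. \qed

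\subsection{Proof of Proposition \ref{prop_range}}
\paragraph{The case $k=n$.}
We reduce to a linear programming problem, in the spirit of \cite{CCL}. With $F$ as in \eqref{minors}, $\V(r)\asymp\sum_\alpha\int_{U_\alpha}|F|^{-1}dq$. Moreover $|F|\asymp\max_dr^d|F_d(q)|$, where $F_d$ collects the determinants of $n$ fields $Z_l$ of total degree $d$. Resolve the product of the nonzero functions $|F_d|^2$ (see Appendix \ref{app_exp}). Then $\V(r)$ is comparable to a finite sum of integrals
$$
\int_{(0,1)^n}\frac{y^c}{\max_dr^dy^{b_d}}\,\frac{dy}{y_1\cdots y_n}=|\ln r|^n\int_{\R_+^n}r^{-\varphi(u)}du,\qquad\varphi(u)=\min_d(d+b_d\cdot u)-c\cdot u,
$$
where $c$ and the $b_d$ are multi-indices and $y_i=r^{u_i}$. If $k=n$, the sum of the integrals $\int r^{2\gamma-\varphi}du$ is $\asymp1$. The upper bound forces $\varphi\leq2\gamma$. By dominated convergence, the lower bound forces one of the sets $\{\varphi=2\gamma\}$ to have positive measure. Some affine function $d+(b_d-c)\cdot u$ is then identically equal to $2\gamma$, so $2\gamma=d$.

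\paragraph{Realization.}
Given a smooth function $h\geq0$ on $\T^5$, consider the fields
\begin{equation}\label{T5}
\partial_1,\quad\partial_4,\quad\partial_5,\quad\cos x_1\,\partial_2+\sin x_1\,\partial_3,\quad h\,(\cos x_1\,\partial_3-\sin x_1\,\partial_2).
\end{equation}
Here $D^2=TM$, and $\V(r)\asymp r^{-5}\int(r+h)^{-1}dx$. With $|z|^2=z_1^2+\dots+z_4^2$ and positive integers $b<c$ and $d$, take
$$
h=\big((|z|^2-z_5^b)^2+z_5^{2c}\big)^d.
$$
For $v\geq0$, the set $\{z\in\R^4:\big||z|^2-v\big|<\varepsilon\}$ has volume $\asymp\varepsilon(v+\varepsilon)$. Integrating in $z_5$ gives
$$
\vol\{h<\varepsilon\}\asymp\varepsilon^\beta,\qquad\beta=\frac1{2d}\Big(1+\frac{b+1}c\Big).
$$
Every rational $\beta\in(0,1)$ is of this form, and then $\V(r)\asymp r^{\beta-6}$. Together with the flat torus, this realizes on $\T^5$ every rational value of $2\gamma-5$ in $[0,1)$, with $k=0$.

On $\T^2$, the fields $\partial_1,z_1^d\partial_2$ give $\V\asymp r^{-2}\int(r+|z_1|)^{-d}dx$. For $d\neq1$ they realize every value of $2\gamma-2$ in $\N$, with $k=0$. For $d=1$ they give $(\gamma,k)=(1,1)$. The fields $\partial_1,z_1^2\partial_2,z_1z_2\partial_2$ give
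$$
\V\asymp r^{-2}\int\frac{dx}{(r+|z_1|)(r+|z_1|+|z_2|)}\asymp r^{-2}\ln^2r.
$$
Heat traces multiply under products. So any rational $2\gamma-n\geq0$ and any $k$ are obtained in dimension $7+2\lceil k/2\rceil\leq k+8$. Flat factors supply the remaining dimensions. \qed

\subsection{Proof of Theorem \ref{thm_DC}}
A quasianalytic Denjoy--Carleman class is contained in a quasianalytic class in the above sense \cite[Section 4]{BM}. So (i) implies (ii) and (iv) by Theorem \ref{thm_qa}, and (ii) implies (iii). Assume now that $\cC$ is not quasianalytic. We disprove (iii) and (iv) within a family modeled on that of \cite[Section 9.4]{CHT}.

\paragraph{Construction.}
For $j\geq1$ let $l_j=2^{-3^j}$. Let $F_j\subset\T$ be the union of two closed arcs: one of center $j\pi$ and radius $l_j$, the other of center $(j+1)\pi$ and radius $l_j^2$. Let $F_j'$ be obtained by doubling both radii. Then $F'_{j+1}\subset F_j$.

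The Banach space of functions on $\T$ with norm $\sup_i\|f^{(i)}\|_\infty/(i!\,\mathsf m_i)$ contains probability densities of arbitrarily small support \cite[Theorem 1.3.5]{Ho}. By convolution, it contains functions $\beta_j:\T\to[0,1]$ equal to $0$ on $F_j$ and to $1$ outside $F'_j$. Choose $\varepsilon_j\in(0,1)$ such that $\varepsilon_{j+1}\leq l_j^2\varepsilon_j$ and such that $h=\sum_j\varepsilon_j\beta_j$ converges in this space. Then
$$
h\leq2\varepsilon_{j+1}\ \text{ on }F_j,\qquad h\geq\varepsilon_j\ \text{ outside }F'_j,\qquad h^{-1}(0)=\{0,\pi\}.
$$
On $\T^2$ take
$$
X_1=\partial_1,\qquad X_2=\big(1-\cos x_1+h(x_2)^2\big)\partial_2.
$$
These fields are of class $\cC$, the step is $3$, and the singular points are $(0,0)$ and $(0,\pi)$. For $|x_1|\leq\pi$ we have $|\eta_r|\asymp r|\xi_1|+r(x_1^2+h^2+r^2)|\xi_2|$. So the part of $\B_r$ lying over $\T\times Y$ has volume
$$
\asymp r^{-2}\int_Y\frac{dx_2}{r+h(x_2)},
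$$
uniformly in $Y\subset\T$.

\paragraph{Oscillation.}
Fix $K>0$ and take $r=K\varepsilon_{j+1}$. The complement of $F'_j$, the small arc of $F'_j$, and $F'_{j+1}$ each contribute $\mathrm O_K(l_j^2/\varepsilon_{j+1})$ to the last integral. The rest of the large arc contributes $\asymp l_j/((1+K)\varepsilon_{j+1})$. Hence, for $j\geq j(K)$,
\begin{equation}\label{osc}
\V(K\varepsilon_{j+1})\asymp\frac{l_j}{\varepsilon_{j+1}^3}\,\frac1{K^2(1+K)},
\end{equation}
with constants independent of $K$.

Over $|x_1|\geq\delta>0$ the volume is $\mathrm O(r^{-2})$, which is negligible. Thus the volume of $\B_r$ concentrates over the point $(0,j\pi)$. By \eqref{twosided}, along $t=\varepsilon_{j+1}^2$ the quotient $\Tr(\mathcal M_fe^{t\triangle})/\Tr(e^{t\triangle})$ tends to $f(0,0)$ for even $j$ and to $f(0,\pi)$ for odd $j$. So $w_\triangle$ does not exist.

If $N$ were regularly varying of index $\gamma$, so would be $\Tr(e^{\triangle/\lambda})$, by Karamata's theorem. Then \eqref{FPV} and \eqref{osc} would give $K^{-2\gamma}\asymp K^{-2}(1+K)^{-1}$ on $(0,\infty)$, which is impossible. For $n>2$ we take the product with a flat torus. \qed

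\section{Microlocal Weyl law in the o-minimal case}

\subsection{An example}
\begin{example}\label{ex_irr}
In \eqref{T5} take $h=(|z|^2-u^\beta)^2+u^2$, where $u=\exp(-1/z_5^2)$ and $\beta\in(0,1)$ is any real number. The same computation as before gives $\vol\{h<\varepsilon\}\asymp\varepsilon^{(1+\beta)/2}|\ln\varepsilon|^{-3/2}$, and this determines the order of $\V$. The flag is definable in $\R_{\rm an,exp}$. The quotient of two definable functions has a limit, so Theorem \ref{thm_omin}(b) turns the order of magnitude into an equivalent:
$$
N(\lambda)\sim\mathrm{Cst}\;\lambda^{(11-\beta)/4}(\ln\lambda)^{-3/2}.
$$
\end{example}

\subsection{Proof of Theorem \ref{thm_omin}}
The amplitudes are not definable, so we treat them as test functions. Let $\mathcal K$ be the disjoint union over $\alpha$ of the compact semialgebraic sets
$$
\overline{U_\alpha}\times[0,1]\times\overline{\R^{n_\alpha}}\times\overline{\R^n},
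$$
where $n_\alpha$ is the number of fields $Z_l$ on $U_\alpha$. Let $\nu_r$ be the measure on $\mathcal K$ whose components are the images of $\langle\zeta_r\rangle^{-n-1}dq\,d\xi$ under $(q,\xi)\mapsto(q,r,\zeta_r,\xi)$. By \eqref{radial} and \eqref{generators}, $\nu_r(1)\asymp\V(r)$. By \eqref{phasez}, for each $A$ of order $0$ there is $G_A\in C^0(\mathcal K)$ such that
\begin{equation}\label{test}
\Tr(Ae^{r^2\triangle})=\nu_r(G_A)+\mathrm O(1).
\end{equation}

Let $P$ be a positive function on $\mathcal K$ that is polynomial on each component. Such functions span a dense subspace of $C^0(\mathcal K)$, and $\nu_r(P)\asymp\nu_r(1)$. By \eqref{size}, $\langle\zeta_r\rangle^{-n-1}d\xi\leq Cr^{-s(n+1)}d\sigma$. Parametrizing the hemisphere stereographically and rescaling, we can therefore write, for small $r$ and a fixed integer $C$,
\begin{equation}\label{cube}
r^C\nu_r(P)=\int_{[0,1]^{2n}}f(r,x)\,dx\geq r^C,\qquad f\text{ definable},\quad0\leq f\leq1.
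\end{equation}

\paragraph{Proof of (a).}
Fix $j\in\N$, and set $\lambda=r^{-2}$ and $\tau=\ln^{[j+1]}\lambda$. Call a positive function $u(\tau)$ \emph{steady} if $u(\tau+c)/u(\tau)\to1$ for every $c$. This means that $u$ is a slowly varying function of $\ln^{[j]}\lambda$. By \eqref{cube} and Proposition \ref{prop_steady}, $\nu_r(P)=v_Pu_P$, where $v_P$ is definable, $u_P$ is steady, and $1/\ln\tau\leq u_P\leq1$.

The definable function $\ln(v_P/v_1)$ is $\mathrm o(\tau)$. Its derivative in $\tau$ has a limit, which must be $0$. So $\nu_r(P)/\nu_r(1)$ is steady and bounded, and its increments from $\tau$ to $\tau+c$ tend to $0$. By density, the increments of $\nu_r(G)/\nu_r(1)$ tend to $0$ for every $G\in C^0(\mathcal K)$.

If $A\geq1$, the quotient $\Tr(Ae^{\triangle/\lambda})/\nu_r(1)$ is bounded below, so it is steady by \eqref{test}. Hence $\Tr(Ae^{\triangle/\lambda})$ is the product of $v_1$ and a slowly varying function of $\ln^{[j]}\lambda$. As a function of $\lambda$, $v_1$ is definable and lies between two powers of $\lambda$. So $\lambda v_1'/v_1$ has a finite limit $\gamma$, and $v_1$ is regularly varying of index $\gamma$.

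The case $j=0$ shows that \eqref{karamata} holds. Together with \eqref{leading}, this gives the formula for $N_A$ and the factorizations of $N$. The index depends only on $D$, by \eqref{FPV} and \eqref{generators}.

\paragraph{Proof of (b).}
By Proposition \ref{prop_pfaff}, each $\nu_r(P)$ is equivalent to a definable function, so $\nu_r(P)/\nu_r(1)$ converges. By density and \eqref{test}, $\Tr(Ae^{r^2\triangle})/\nu_r(1)$ converges for every $A$ of order $0$. The limit is positive when $A$ is the identity. We conclude with the remarks of Section \ref{sec_prelim}. \qed

\begin{remark}\label{rem_open}
For arbitrary $\mathfrak S$, the proof shows that the values of $\Tr(Ae^{t\triangle})/\Tr(e^{t\triangle})$ at $t$ and $t'$ differ by $\mathrm o(1)$ whenever $\ln^{[j]}(1/t')/\ln^{[j]}(1/t)$ is fixed, for some $j$. So $W_\triangle$ could fail to exist only through an oscillation that is slow on every iterated logarithmic scale. We have not been able to exclude this.
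\end{remark}

\appendix
\part{Appendix}

\section{Expansions of quasianalytic integrals}\label{app_exp}
Let $\cC$ be a quasianalytic class. We use the resolution theorem of Bierstone and Milman \cite[Theorem 5.9]{BM} in the following form. Let $f\not\equiv0$ be of class $\cC$ on a connected $\cC$-manifold. Over a neighborhood of any compact set, there is a finite composition $\pi$ of blowings-up such that $(f\circ\pi)\det d\pi$ is, in suitable coordinates near each point, a monomial times a nonvanishing function. The map $\pi$ is proper, and is a diffeomorphism outside null sets. Every factor of class $\cC$ of such a product has the same form: this is true of its Taylor series, and one concludes by quasianalyticity and division by coordinates.

The next proof follows the classical method of \cite{At,Je}.

\begin{lemma}\label{lem_exp}
Let $Y$ be a connected $\cC$-manifold of dimension $e$ with a smooth measure $dw$, and let $Y_0\subset Y$ be compact. Let $\rho:Y\to\R$ and $F:Y\times\R\to\R^{e'+1}$ be of class $\cC$, with $\rho\not\equiv0$ and $F(w,r)\neq0$ for $r\neq0$. There is $\ell\in\N^*$ such that, for every $K\in\N$ and every smooth $G$ on $Y\times\R\times\mathbb S^{e'}$ supported over $Y_0$,
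$$
I(r)=\int_{\rho>0}G\Big(w,r,\frac F{|F|}\Big)|F|^{-K}dw\ \sim\ \sum_{j\geq j_0}\sum_{i=0}^ec_{ij}\,r^{j/\ell}|\ln r|^i\qquad\text{as }r\to0^+.
$$
\end{lemma}

\begin{proof}
We may assume that $G$ vanishes for $|r|\geq1$. Resolve $r\rho|F|^2$ near $Y_0\times[-1,1]$. In local coordinates $y$ upstairs, $r$, $\rho$, $|F|^2$ and the Jacobian are monomials times units. The monomial for $|F|^2$ is a square $y^{2\beta}$. Each component of $F$ is $\mathrm O(|y^\beta|)$, hence smoothly divisible by $y^\beta$. Thus $F/|F|$ extends smoothly from each open orthant, and on each orthant $r$ and $\rho$ have constant signs.

Take a finite partition of unity upstairs. Charts centered at points where $r\neq0$ do not contribute for small $r$. In the others we absorb a unit into one coordinate, so that $|r|=|y^a|$ with $a\neq0$. Near $0$, the measure $I(r)\,dr$ is then a finite sum of images, under $y\mapsto y^a$, of measures $y^bh(y)\,dy$ on $(0,\infty)^{e+1}$. Here $h\in C_c^\infty(\R^{e+1})$ and $b\in\Z^{e+1}$. If $a_i=0$ then $b_i\geq0$, because $F$ vanishes only where $r$ does.

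For large $\mathrm{Re}\,z$, the integral of $r^z$ against such an image is $\int y^{az+b}h(y)\,dy$. Integrate by parts $L$ times in each variable with $a_i>0$. This produces the factor
$$
\prod_{a_i>0}\ \prod_{l=1}^L(a_iz+b_i+l)^{-1},
$$
times an integral that is holomorphic and bounded in any given vertical strip once $L$ is large. So the Mellin transform is meromorphic, and decreases rapidly in vertical strips. Its poles have order at most $e+1$. They lie in $\ell^{-1}\Z$, where $\ell$ is a common multiple of all the nonzero $a_i$ in all the charts. Since $I$ is continuous on $(0,\infty)$, Mellin inversion and a shift of the contour give the expansion.
\end{proof}

\section{Integrals of definable functions}\label{app_def}
Let $\mathfrak S$ be an o-minimal structure containing $\exp$. We use monotonicity, cell decomposition, uniform finiteness and definable choice \cite{vdD}. Throughout this appendix,
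$$
V(\tau)=\int_{[0,1]^e}f(\tau,x)\,dx>0,\qquad f\text{ definable},\quad0\leq f\leq1,\quad\tau\to+\infty.
$$
For subanalytic $f$, the form of $V$ is known from \cite{LR}. In general $V$ is not definable.

\subsection{Arbitrary o-minimal structures}

\begin{proposition}\label{prop_steady}
Assume that $V\geq1/R$, where $R(\tau)$ is an iterate of $\exp$. Then, for large $\tau$, $V=vu$ with $v$ definable and $1/\ln\tau\leq u\leq1$, and $u(\tau+c)/u(\tau)\to1$ for every $c$.
\end{proposition}

\begin{proof}
We first spread out the mass by definable substitutions, until it fills a fraction $1/\ln\tau$ of a cube. An estimate with absolute error is then enough.

\emph{Step 1: one variable.} Put $R_0=R$ and $R_{i+1}=\ln(1+R_i)$, and fix $J$ such that $R_J=\mathrm O(\ln\ln\tau)$. Let $h\geq0$ be bounded and monotone on an interval of length at most $R_i$, and let $x$ be the distance to the end where $h$ is largest. In the variable $\ln(1+x)$, the measure $h\,dx$ lives on an interval of length at most $R_{i+1}$, and its density is
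$$
(1+x)h\leq\sup h+\int h.
$$
Now let $h(w,x)\geq0$ be definable and bounded in $x\in[0,1]$, where the parameter $w$ includes $\tau$. Dilate $[0,1]$ onto $[0,R]$. Then, $J$ times in succession, cut into intervals of monotonicity and make the above substitution on each of them. The construction is definable, and the number of intervals is bounded independently of $w$. Place the final intervals end to end, and shrink them by a factor $CR_J$ so that they fit in $[0,1]$.

We find that $h(w,x)\,dx$ is the image, under a definable map, of a measure $h_1(w)\theta(w,z)\,dz$ on $[0,1]$. Here $h_1$ is the supremum of the new density, $h_1$ and $\theta$ are definable, $0\leq\theta\leq1$, and
$$
h_1(w)\leq CR_J\Big(R^{-1}\sup_xh(w,x)+\int_0^1h(w,x)\,dx\Big).
$$

\emph{Step 2: iteration.} Apply Step 1 to $f_0=f$ in the variable $x_e$, then to the resulting function $f_1$ in the variable $x_{e-1}$, and so on. We obtain $V=vu$, where $v=f_e$ is definable and
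$$
u(\tau)=\int_{[0,1]^e}\theta(\tau,z)\,dz.
$$
The function $\theta$ is the product of the successive factors, composed with the later substitutions. It is definable, with values in $[0,1]$. For fixed $\tau$, the quantities $m_i=R^{-1}\sup f_i+\int f_i$ satisfy $m_0\leq2V$ and $m_{i+1}\leq CR_Jm_i$. Hence $v\leq CR_J^eV\leq V\ln\tau$ for large $\tau$.

\emph{Step 3: increments.} Fix $c>0$. Let $Z_\tau\subset[0,1]^{e+1}$ be the region between the graphs of $\theta(\tau,\cdot)$ and $\theta(\tau+c,\cdot)$. Let $\varrho(\tau)\geq0$ be the supremum of the sides of the axis-parallel cubes contained in $Z_\tau$. The total variation of $\theta(\cdot,z)$ is bounded uniformly in $z$, so $\vol(Z_\tau)$ is integrable in $\tau$ at infinity. Hence so is $\varrho^{e+1}$. Since $\varrho$ is definable, $\varrho^{e+1}\leq1/\tau$ for large $\tau$.

Conversely, $\vol(Z_\tau)\leq C\varrho(\tau)$. To see this, take $\varrho'>\varrho(\tau)$ and erode $Z_\tau$ by a segment of length $\varrho'$, in each coordinate direction in turn. Each erosion removes a volume at most $C\varrho'$, since the sets of a definable family meet lines in a bounded number of intervals. Nothing remains at the end. Therefore
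$$
|u(\tau+c)-u(\tau)|\leq\vol(Z_\tau)\leq C\tau^{-1/(e+1)}=\mathrm o(u(\tau)).\qedhere
$$
\end{proof}

\subsection{Pfaffian closures}
Let $\mathfrak S$ be the Pfaffian closure of a polynomially bounded o-minimal structure $\mathfrak R$ with analytic cell decomposition. ``Definable'' still refers to $\mathfrak S$. We use two published results.
\begin{itemize}
\item \cite[Main Theorem and Corollary 1]{LS}: every definable set is a finite union of coordinate projections of sets $Y\cap W$. Here $Y$ is $\mathfrak R$-definable, and $W$ is a definable submanifold with $T_zW=\Theta(z)$, for an $\mathfrak R$-definable $C^1$ distribution $\Theta$ on an $\mathfrak R$-definable $C^2$ manifold.
\item The Wilkie inequality \cite[Section 5]{vdD97}: in an elementary extension of $\mathfrak R$ generated by $d$ elements, the value group of the ring of bounded elements has dimension at most $d$ over the field of exponents of $\mathfrak R$.
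\end{itemize}

\begin{proposition}\label{prop_pfaff}
The function $V$ is asymptotically equivalent to a definable function.
\end{proposition}

The proof rests on the next lemma, which adapts Rosenlicht's asymptotic integration in Hardy fields of finite rank \cite{Ro} to functions with parameters.

\begin{lemma}\label{lem_int}
Let $f(w,x)\geq0$ be definable, with $x\in\R$, and let $\varepsilon>0$. There is a definable $G$ such that $(1+\varepsilon)^{-1}f\leq\partial_xG\leq(1+\varepsilon)f$ almost everywhere.
\end{lemma}

\begin{proof}
Call a set \emph{good} if it is the set where these inequalities hold for some definable $G$. If finitely many good sets cover almost everything, we define $G$ piecewise. Otherwise there is an ultrafilter $\cU$ on the $(w,x)$-space which contains no null set and no good set. The germs along $\cU$ of definable functions form a field, with derivation $h'=\partial_xh$. In this field $f\neq0$, since $\{f=0\}$ is good. We reach a contradiction by finding $G$ with $G'/f\to1$ along $\cU$.

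\emph{Step 1: there is a definable map $\varphi$, with values in some $\R^d$, such that every germ $f^{(j)}$ equals $g_j\circ\varphi$ for an $\mathfrak R$-definable $g_j$.}

Apply the first result above to the graph of $f$. By definable choice, one of the sets $Y\cap W$ has a definable section $\varphi$ over a member of $\cU$. Let $\pi$ be the projection onto $(w,x)$. We construct $\mathfrak R$-definable sets $Y_j$ and functions $g_j$ such that $\varphi^{-1}(Y_j)\in\cU$, and such that $g_j=f^{(j)}\circ\pi$ at all points of $Y_j\cap W$ near whose projection $f$ is $C^j$. We start with $Y_0$ equal to the intersection of $Y$ with the domain of $\Theta$, and with a coordinate function $g_0$.

Given $Y_j$, choose an $\mathfrak R$-definable $C^2$ cell $C\subset Y_j$ with $\varphi^{-1}(C)\in\cU$, of minimal dimension. By minimality, we may discard from $C$ any closed $\mathfrak R$-definable subset of smaller dimension. So we may assume that $g_j$ is $C^1$ on $C$. Almost everywhere on $\varphi^{-1}(C)$, the vector $\partial_x\varphi$ is a lift of $\partial_x$ lying in $\Theta\cap TC$. After shrinking $C$ to an open subset, definable choice thus gives an $\mathfrak R$-definable $C^1$ vector field $Z$ on $C$ consisting of such lifts. Its trajectories are tangent to $\Theta$. By uniqueness for ordinary differential equations, those starting in $W$ stay in $W$ for a short time. We can therefore take $Y_{j+1}=C$ and $g_{j+1}=Zg_j$.

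\emph{Step 2: logarithmic derivatives.} Write $h^\dagger=h'/h$. Call a germ $h\neq0$ \emph{inert} if $h\asymp c$ on a member of $\cU$, for a definable function $c$ of $w$ alone. Multiplying $c$ by a real number, we then have $h/c\to1$. Call $h$ \emph{active} otherwise. We claim that
\begin{equation}\label{hopital}
\text{if $h$ is active and $b$ is bounded, then $h^\dagger\neq0$ and $b'/h^\dagger\to0$.}
\end{equation}
If not, there is an open cell in $\cU$ on which $b$ and $h$ are $C^1$, $h$ and $b'$ have constant signs, $|b|\leq C$ and $|h^\dagger|\leq C|b'|$. The oscillation of $\ln|h|$ on each fiber $\{w=\mathrm{const}\}$ of the cell is then at most $2C^2$. Evaluating $h$ along a definable section shows that $h$ is inert. This proves \eqref{hopital}.

Let $\mathcal E=\R(f,f',f'',\dots)$. There are no active $h_0,\dots,h_d\in\mathcal E$ with $h_{i+1}^\dagger/h_i^\dagger\to0$ for all $i$. Indeed, by Step 1 and the Wilkie inequality, some nontrivial real combination $b=\sum\alpha_i\ln|h_i|$ would be bounded. For the first $i$ with $\alpha_i\neq0$ we would get $b'/h_i^\dagger\to\alpha_i$, contrary to \eqref{hopital}.

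\emph{Step 3: integration.} If $f$ is inert, say $f/c\to1$, take $G=cx$. Otherwise, by Step 2 there is an active $u\in\mathcal E$ such that $u^\dagger/h^\dagger$ is bounded for every active $h\in\mathcal E$. Put $h=f/u^\dagger$. If $h$ is inert, say $h/c\to1$, take $G=c\ln|u|$. If $h$ is active, then $b=u^\dagger/h^\dagger$ is bounded, and $G=hb$ satisfies
$$
G'/f=1+b'/u^\dagger\to1
$$
by \eqref{hopital}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_pfaff}]
Let $G$ be as in Lemma \ref{lem_int}. Outside a definable null set of parameters, $\int_0^1\partial_xG\,dx$ is a finite sum of differences of one-sided limits of $G$. It is therefore definable. We apply this to the $e$ variables in turn. A definable null set has null fibers over all but finitely many $\tau$. So we obtain a definable $v_\varepsilon$ such that
$$
(1+\varepsilon)^{-e}\leq V/v_\varepsilon\leq(1+\varepsilon)^e
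$$
for large $\tau$. The definable function $v_\varepsilon/v_1$ has a finite positive limit. Hence $\limsup V/v_1\leq(1+\varepsilon)^{2e}\liminf V/v_1$ for every $\varepsilon>0$, and $V/v_1$ converges to a positive number.
\end{proof}

\end{document}
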